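\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage[english]{babel}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\eps{\varepsilon}
\def\Leb{\mathrm{Leb}}
\def\one{\mathbf 1}

\title{\LARGE{\textbf{Real-analytic nearly integrable Hamiltonians which are ergodic on the complement of their KAM tori}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For any number $n\geq 3$ of degrees of freedom, we construct a real-analytic family of Hamiltonians $H_\eps$, with $H_0$ integrable and isoenergetically non-degenerate, such that for every small $\eps\neq0$ a compact energy level carries a dense orbit. Up to a set of measure zero, this level is the union of KAM tori and of a single ergodic component, which is open and dense. If the first integrals of $H_0$ are only required to be smooth, this component can moreover be given non-zero Lyapunov exponents. The integrable systems are ``a priori'' unstable, and their phase space is constructed along with them.
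\end{abstract}

\section{Introduction and statement of the results}\label{s1}

\subsection{Introduction}\label{s11}

Let $(M,\Omega)$ be a real-analytic symplectic manifold of dimension $2n$, and consider a real-analytic family of Hamiltonians
\[ H_\eps=H_0+\eps H_1+\eps^2H_2+\cdots \]
where $H_0$ is integrable in the sense of Liouville and has compact energy levels. For $\eps=0$, an open and dense part of $M$ is filled with invariant Lagrangian tori, and near each of them there are action-angle coordinates in which $H_0$ is a function $h_0$ of the actions. We are interested in the non-degenerate case, where Arnold's determinant
\begin{equation}\label{arnold}
\det\begin{pmatrix} \nabla^2 h_0 & {}^t\nabla h_0\\ \nabla h_0 & 0\end{pmatrix}
\end{equation}
does not vanish, and in the following question. Can one orbit of $H_\eps$ be dense in a whole energy level?

\subsubsection{KAM stability and the quasi-ergodic hypothesis}

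By the KAM theorem (\cite{Arn63}), most of the energy level is still covered by invariant tori when $\eps$ is small, so the flow is not ergodic. For $n=2$ these tori separate the level and there is no dense orbit. For $n\geq3$ they do not, and the quasi-ergodic hypothesis of the Ehrenfests and Birkhoff predicts that a typical Hamiltonian has a dense orbit on a typical level. A more precise picture is usually expected: the tori form a nowhere dense set of large measure, and they are surrounded by one ``chaotic sea'', in which almost every orbit is dense.

Herman showed that the hypothesis fails for open sets of Hamiltonians on some symplectic manifolds (see \cite{Yoc92}). Near a non-degenerate integrable system, the existence of a single example is already a problem, which Herman posed in \cite{Her98} for smooth perturbations of $\frac12|I|^2$.

\subsubsection{Arnold diffusion and large orbit closures}

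The mechanism discovered by Arnold (\cite{Arn64}) gives orbits whose actions travel far. We refer to \cite{KZ20} for generic smooth perturbations of convex systems, and to the recent preprint of Gulkanov \cite{Gul26} for generic analytic systems, without convexity. In the smooth category this mechanism also produces orbits whose closure has maximal Hausdorff dimension (\cite{KS12}) or large measure (\cite{KZZ10}, \cite{GK14}). Large robustly transitive sets were constructed near ``a priori'' unstable systems in \cite{NP12}, and by analytic perturbations of certain product maps in \cite{Par26}.

In these works the orbit follows a part of the phase space which is well understood. A dense orbit has to enter every open set, including those which lie deep inside the stochastic layers, so one needs some control of the dynamics everywhere. Analyticity makes this harder, since a perturbation which corrects the dynamics at one place changes it at all the others.

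\subsubsection{Degenerate systems and essential coexistence}

More is known when the KAM theorem does not apply. Katok (\cite{Kat73}) obtained smooth ergodic perturbations of degenerate integrable systems, and Fayad and Saprykina (\cite{FS21}) obtained analytic perturbations of a degenerate system which are topologically weakly mixing on an unbounded level.

Away from integrable systems, one speaks of \emph{essential coexistence} when an open and dense ergodic component with non-zero Lyapunov exponents has a complement of positive measure on which the exponents vanish. Smooth volume-preserving examples go back to \cite{HPT13}. A smooth Hamiltonian example is given in \cite{CHPZ22}; its regular part consists of periodic orbits rather than KAM tori. In the analytic category, Berger (\cite{Ber21}) constructed symplectic maps of surfaces with both chaotic and elliptic behaviour, the chaotic part not being dense. We do not know of any earlier real-analytic Hamiltonian, close to integrable or not, with a compact level carrying both a dense orbit and a set of KAM tori of positive measure.

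\subsubsection{Superconductivity channels}\label{channels}

Our starting point is the non-convex Hamiltonian $I_1I_2$. It is constant on the line $\{I_2=0\}$, and a perturbation $\eps g(\theta_1)$ makes $I_1$ drift along this line (\cite{Nek77}). Bounemoura and Kaloshin (\cite{BK14}) proved that such a \emph{superconductivity channel} produces a drift of order one for an open and dense set of perturbations. If the perturbation acts by periodic kicks, then every line $\{I_2=p/q\}$ is a channel. A dense set of orbits then drifts, although most orbits lie on invariant tori. This coexistence was observed by Herman (\cite{Her92}); see also \cite{FF19}. These systems are analytic and explicitly solvable, but they are not transitive, because $I_2$ is conserved.

\subsubsection{Preliminary description of the examples}

We will assemble six copies of such systems into one analytic flow which has no conserved quantity on its energy level, and which can still be described completely. Theorem~\ref{thm1} gives, for all $n\geq3$, a family $H_\eps$ as above such that, for \emph{every} small $\eps\neq0$, almost every orbit of the level $\{H_\eps=0\}$ either lies on a KAM torus or is dense in the level. Theorem~\ref{thm2} adds non-zero Lyapunov exponents, and so gives essential coexistence in a real-analytic nearly integrable system.

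\subsubsection{Heuristic description of the proof}

There are three steps. The first one shows that analytic flows can have very simple discontinuous return maps. Consider the saddle $xy-\kappa(z)$, where $z$ stands for the remaining variables. On the zero level, an orbit leaves the saddle by one branch or the other according to the sign of $\kappa(z)$. During the passage, $z$ follows the flow of $\kappa$ for a time $\log|\kappa|$. This singular twist is the usual source of a stochastic layer. It is cancelled exactly by two further passages through saddles $xy+\kappa(z)/2$. What remains is a \emph{switch}, which exchanges two copies of the section over $\{\kappa<0\}$ and does nothing else. Two such switches, whose boundaries are at distance $\eps$, act only on a window of width $\eps$, and they cancel each other when $\eps=0$.

In the second step, the channels carry an open and dense set of orbits into the windows. The return map to a window is complicated, but we never have to study it. When an orbit comes back to the window, a switch sends it to a copy of the system running backwards, which undoes the whole excursion. The map induced on the windows is therefore ours to choose.

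In the third step, we choose this induced map to be ergodic. While $I_1$ is in its window we move $(\theta_2,I_2)$, and while $I_2$ is in its window we move $(\theta_1,I_1)$. On the intersection of the two windows we obtain a product of weakly mixing maps.

Several ingredients are borrowed. The mirror copy is the device of Wilson's plug (\cite{Wil66}, and \cite{Gin95} in the Hamiltonian case) and of reversible computation (\cite{Ben73}). The switch is a Fredkin gate (\cite{FT82}), and we combine switches by commutators as in \cite{Bar89}. The third step imitates linked twist maps (\cite{BE80}) and uses Anzai's skew products (\cite{Anz51}), with an approximation argument in the spirit of \cite{AK70}. Analytic symplectic examples are built by gluing in \cite{Ber21}.

\subsubsection{Prospects}

Our results are examples, and they say nothing about generic perturbations. They concern one energy level, because the cancellation of the twists holds on that level only. Also, the saddles are already present in $H_0$, and $M$ is not $\T^n\times\R^n$. So we do not answer the analytic version of Herman's question for $\frac12|I|^2$. It would be interesting to know whether there are similar examples in $\R^{2n}$, or on an interval of energies.

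\subsection{Main results}\label{s12}

\subsubsection{Definitions}

We set $\T=\R/\Z$, and analytic always means real-analytic. A family $H_\eps$ is analytic if $(\eps,m)\mapsto H_\eps(m)$ is analytic.

We say that $H_0$ is \emph{integrable with analytic} (respectively \emph{smooth}) \emph{integrals} if there are analytic (respectively $C^\infty$) functions $f_1,\dots,f_{n-1}$ on $M$ such that $H_0,f_1,\dots,f_{n-1}$ are in involution, and independent on an open and dense set. It is \emph{non-degenerate} on a level $\Sigma_0$ if an open subset of full measure of $\Sigma_0$ is filled with invariant Lagrangian tori, near which there are analytic action-angle coordinates, and on which~\eqref{arnold} is non-zero.

A \emph{KAM torus} is an invariant analytic Lagrangian torus on which the flow is analytically conjugate to a linear flow with Diophantine frequency.

\subsubsection{Statements}

\begin{theorem}\label{thm1}
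For every $n\geq3$, there exist an analytic symplectic manifold $M$ of dimension $2n$ and an analytic family of Hamiltonians $H_\eps:M\to\R$, $|\eps|<\eps_0$, with the following properties. The levels $\Sigma_\eps=\{H_\eps=0\}$ are compact, connected and regular, and $H_0$ is integrable with analytic integrals and non-degenerate on $\Sigma_0$. Let $\mu_\eps$ be the Liouville probability measure of $\Sigma_\eps$. For every $0<|\eps|<\eps_0$, there is an open and dense invariant set $U_\eps\subset\Sigma_\eps$ such that:
\begin{enumerate}
\item[$(1)$] the flow is ergodic on $U_\eps$ with respect to $\mu_\eps$, and almost every orbit in $U_\eps$ is dense in $\Sigma_\eps$;
\item[$(2)$] almost every point of $\Sigma_\eps\setminus U_\eps$ lies on a KAM torus;
\item[$(3)$] for every $0<\eta<1$ we have $\mu_\eps(U_\eps)\leq C_\eta|\eps|^\eta$, with $C_\eta$ independent of $\eps$.
\end{enumerate}
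\end{theorem}

In particular, any two non-empty open subsets of $\Sigma_\eps$ are connected by an orbit, and the threshold $\eps_0$ does not depend on these sets. Every continuous first integral on $\Sigma_\eps$ is constant, and every KAM torus in $\Sigma_\eps$ is Lyapunov unstable.

If we ask less of the first integrals of $H_0$, the component $U_\eps$ can be made chaotic.

\begin{theorem}\label{thm2}
For every $n\geq3$, there is an analytic family $H_\eps$ with all the properties of Theorem~\ref{thm1}, except that $H_0$ is integrable with smooth integrals, and such that for every $0<|\eps|<\eps_0$:
\begin{enumerate}
\item[$(4)$] at almost every point of $U_\eps$, the flow on $\Sigma_\eps$ has $n-1$ positive and $n-1$ negative Lyapunov exponents.
\end{enumerate}
\end{theorem}

Since $\Sigma_\eps$ has dimension $2n-1$, the only zero exponent on $U_\eps$ is that of the direction of the flow. By Pesin's formula, $\mu_\eps$ has positive entropy.

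\subsubsection{Comments on the regularity}

In both theorems the Hamiltonians themselves are analytic. The manifold $M$ will be relatively compact in a larger one, and the family extends analytically to a neighbourhood of its closure. Hence, for small $\eps$, the difference $H_\eps-H_0$ is of order $\eps$ on a complex neighbourhood of $M$ which does not depend on $\eps$. The notion of integrability in Theorem~\ref{thm2}, an analytic Hamiltonian with smooth integrals, is the one found in \cite{BT00}.

\subsubsection{Comments on the geometry}

The restriction $n\geq3$ is necessary, by the KAM theorem. The Hamiltonian $H_0$ is ``a priori'' unstable: like the product of a pendulum and rotators, it has normally hyperbolic invariant manifolds, whose separatrices divide $\Sigma_0$ into finitely many regions filled with tori. In each region the twist is indefinite, and this lack of convexity is what provides the channels. The symplectic form is not exact, as $M$ contains symplectic tori of dimension $2n-2$.

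\section{Proof of Theorem~\ref{thm1} and Theorem~\ref{thm2}}\label{s2}

In \S\ref{s21} we reduce the construction of $H_\eps$ to that of a piecewise analytic map, written as a product of elementary maps. The three ingredients of this map are prepared in \S\ref{s22}, and the theorems are proved in \S\ref{s23}. Two lemmas on cohomological equations are postponed to Appendix~\ref{app}.

\subsection{Preliminary reductions}\label{s21}

\subsubsection{Elementary maps and words}

The Hamiltonian vector field of a function $K$ is defined by $i_{X_K}\Omega=dK$, and its flow is denoted by $\varphi_K^t$. Let $d=n-1\geq2$ and
\[ N=\T^d\times\T^d\ni z=(\theta,I),\qquad \omega=\sum_{i=1}^d d\theta_i\wedge dI_i. \]
Note that the actions are periodic too. We work on the union of six copies of $N$, called \emph{sheets},
\[ X=N\times\{1,2,3,\bar1,\bar2,\bar3\}, \]
endowed with the Lebesgue measure. The parameter $\eps$ and the energy $E$ both range in $(-1/2,1/2)$.

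A family $G=(G_\eps)$ of symplectic diffeomorphisms of $N$ is \emph{admissible} if it is analytic in $(\eps,z)$ and $\partial_\eps G_\eps=X_{k_\eps}\circ G_\eps$ for an analytic family of functions $k_\eps:N\to\R$. Admissible families form a group, which contains all constant analytic families. We use two kinds of \emph{elementary maps} of $X$.

\medskip

$(E.1)$ For an admissible family $G$ and a sheet $a$, the map $G[a]$ acts as $G_\eps$ on the sheet $a$ and as the identity on the other sheets.

\medskip

$(E.2)$ Let $\kappa(z)=c\,(\sin2\pi I_j\pm\eps)$, where $j\in\{1,2\}$ and $c\in\{1/4,-1/8\}$, and let $a\neq b$ be two sheets. On these two sheets, the map $S[\kappa;a,b]$ is defined where $\kappa(z)+E\neq0$. It replaces $z$ by
\[ \varphi_\kappa^{\log|\kappa(z)+E|}(z), \]
and it exchanges $a$ and $b$ if and only if $\kappa(z)+E<0$. On the other sheets it is the identity.

\medskip

A \emph{word} is a finite sequence of elementary maps, written as a product and applied from right to left. We denote the resulting map by $P_{\eps,E}$. A point of $X$ is \emph{regular} for the word if the elementary maps can be applied to it one after the other. Each elementary map is an analytic symplectic diffeomorphism of an open set of full measure of $X$. So the regular points form an open set of full measure, and $P_{\eps,E}$ is an invertible measure-preserving transformation modulo null sets.

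\subsubsection{Realization of a word}

\begin{proposition}\label{real}
For every word there exist an analytic symplectic manifold $(M,\Omega)$ of dimension $2n$ and an analytic family $H_\eps:M\to\R$, $|\eps|<\eps_0$, with the following properties.
\begin{enumerate}
\item[$(i)$] The levels $\Sigma_\eps=\{H_\eps=0\}$ are compact, regular and diffeomorphic to each other. Each of them contains an analytically embedded copy of $X$, transverse to the flow, on which $\Omega$ restricts to $\omega$. At regular points, the first return map to $X$ is $P_{\eps,0}$ and the return time $\tau_\eps$ is analytic.
\item[$(ii)$] Modulo null sets, the flow on $(\Sigma_\eps,\mu_\eps)$ is the special flow over $P_{\eps,0}$ with roof $\tau_\eps$. We have $\tau_\eps\geq1$, and $\tau_\eps$ is bounded in $L^p(X)$ uniformly in $\eps$, for every $p<\infty$.
\item[$(iii)$] There is an embedded copy of $(-1/4,1/4)\times X$ in $M$, transverse to the flow of $H_0$, on which $H_0=E$ and $\Omega$ restricts to $\omega$. The return map of this flow is $P_{0,E}$, and the union of the orbits of the regular points is dense in $M$.
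\item[$(iv)$] If, for all the families $G$ in the word, $G_0$ preserves the functions $\cos2\pi I_i$, $1\leq i\leq d$, then $H_0$ is integrable with analytic integrals.
\end{enumerate}
\end{proposition}

The proof relies on Cartan's Theorem B for real-analytic manifolds (\cite{Car57}, \cite{Gra58}), in the following form. Let $(V_\nu)$ be an open cover of a second countable analytic manifold, and let $k_{\nu\nu'}$ be analytic functions on $V_\nu\cap V_{\nu'}$ which form an additive cocycle. Then $k_{\nu\nu'}=k_\nu-k_{\nu'}$ for some analytic functions $k_\nu$ on $V_\nu$.

\begin{proof}[Proof of Proposition~\ref{real}]
Adding identity maps of type $(E.1)$, we may assume that the word contains at least three maps of this type. We first construct a manifold $M_\eps$ for each $\eps$, and then we identify these manifolds.

\medskip

\emph{The pieces.} A \emph{pipe} is the manifold $[0,1]\times(-1/2,1/2)\times N$, with coordinates $(t,E,z)$, the form $dt\wedge dE+\omega$ and the Hamiltonian $H=E$. Its flow goes from the entrance face $\{t=0\}$ to the exit face $\{t=1\}$ in time one, without changing $(E,z)$.

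For $\kappa$ as in $(E.2)$, consider $\R^2\times N$ with the form $dy\wedge dx+\omega$ and the Hamiltonian $H=xy-\kappa(z)$. The equations of motion are
\[ \dot x=-x,\qquad \dot y=y,\qquad \dot z=-X_\kappa(z). \]
The associated \emph{block} is the set $\{|x|\leq1,\ |y|\leq1,\ |H|<1/2\}$. Since $|\kappa|\leq3/8$, we have $|xy|<7/8$ in the block. So it has four disjoint faces: two entrances $\{x=\pm1\}$ and two exits $\{y=\pm1\}$. Each face is identified with $(-1/2,1/2)\times N$ by $(E,z)=(H,z)$. The orbit which enters at the point $(E,z)$ of the face $\{x=s\}$, $s=\pm1$, starts with $y=s(\kappa(z)+E)$. If $\kappa(z)+E\neq0$, it leaves after the time $-\log|\kappa(z)+E|$, through the face $\{y=s\,\mathrm{sign}(\kappa(z)+E)\}$, at the point
\[ \big(E,\varphi_\kappa^{\log|\kappa(z)+E|}(z)\big). \]
If we label $a$ the faces $\{x=1\}$, $\{y=1\}$ and $b$ the faces $\{x=-1\}$, $\{y=-1\}$, this is the map $S[\kappa;a,b]$.

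Every face has a two-sided collar, with coordinates $(t,E,z)$, $|t|<t_0$, obtained by flowing the point $(E,z)$ of the face for a time $t$. We take $t_0=\frac13\log\frac87$, so that the collars of one piece are disjoint. The symplectic form restricts to $\omega$ on the face, it is invariant under the flow, and its contraction with $\partial_t$ is $dE$. Hence it equals $dt\wedge dE+\omega$ on the collar.

\medskip

\emph{The gluing.} To each elementary map of the word we associate a layer, with six entrances and six exits labelled by the sheets. For $G[a]$ the layer consists of six pipes. For $S[\kappa;a,b]$ it consists of the above block and four pipes. We arrange the layers cyclically, in the order in which the maps are applied, and glue each exit to the entrance of the next layer with the same label. The gluing is the identity in collar coordinates, except at the exit $a$ of a layer $G[a]$, where it is
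\[ (t,E,z)\mapsto(t,E,G_\eps(z)). \]
These maps are symplectic, preserve $H$, and are analytic in all variables including $\eps$. We obtain an analytic manifold $\mathcal M$ and a proper analytic map $(\eps,H):\mathcal M\to(-1/2,1/2)^2$. The fibres $M_\eps$ of the function $\eps$ are symplectic manifolds of dimension $2n$. The pieces, enlarged by their collars, form a finite open cover $(V_\nu)$ of $\mathcal M$ without triple intersections.

The critical points of $H$ on $M_\eps$ lie in the blocks and satisfy $x=y=0$, $d\kappa=0$. As $0$ is a regular value of $\kappa$, the zero level of $H$ in $M_\eps$ is regular. These levels are compact, and they are diffeomorphic to each other by Ehresmann's theorem.

\medskip

\emph{The identification.} Let $\partial^\nu$ be the vector field $\partial/\partial\eps$ on $V_\nu$, taken in the coordinates in which the piece was defined. We claim that on $V_\nu\cap V_{\nu'}$, the difference $\partial^\nu-\partial^{\nu'}$ is the fibrewise Hamiltonian vector field of an analytic function $k_{\nu\nu'}$. Indeed, in a block $\eps$ enters $H$ only through the additive constant $\mp c\eps$. So passing to collar coordinates changes $\partial/\partial\eps$ by a constant multiple of $\partial_E$, which is the Hamiltonian vector field of a multiple of $t$. Gluing by $G_\eps$ changes it by $X_{k_\eps}$, because $G$ is admissible. This proves the claim.

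We may choose $k_{\nu'\nu}=-k_{\nu\nu'}$, and as there are no triple intersections these functions form a cocycle. Writing $k_{\nu\nu'}=k_\nu-k_{\nu'}$, we see that
\[ Y=\partial^\nu-X_{k_\nu} \]
is a well-defined analytic vector field on $\mathcal M$. It satisfies $d\eps(Y)=1$, and its local flow maps fibres to fibres symplectically. Let $M=\{|H|<1/4\}\subset M_0$. By properness, for $|\eps|<\eps_0$ small, the time-$\eps$ map of $Y$ is a symplectic embedding $\Phi_\eps$ of a neighbourhood of the closure of $M$ into $M_\eps$. The time-$(-\eps)$ map is defined on the zero level of $M_\eps$ and changes $H$ by $O(\eps)$, so $\Phi_\eps(M)$ contains this level. We set $H_\eps=H\circ\Phi_\eps$. It is now enough to check $(i)$--$(iv)$ in $M_\eps$.

\medskip

\emph{The properties.} The section is the union of the entrance faces of the first layer. Orbits cross the layers in cyclic order, so the return map is the word, and $(i)$ follows.

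Each piece, apart from the null set $\{xy=0\}$ in a block, is swept out by the orbit segments going from its entrances to its exits. Almost every point of an entrance face comes from a regular point of the section, and in collar coordinates the Liouville measure is proportional to $dt\,dz$. This gives $(iii)$ and the first part of $(ii)$. The roof is a finite sum of positive terms. Some are equal to $1$, and the others are of the form $-\log|\kappa|$ composed with a measure-preserving map. The zeros of $\kappa$ are simple, uniformly for $|\eps|<\eps_0$, so these terms are uniformly bounded in every $L^p$.

Finally, on each piece the functions $\cos2\pi I_i$ commute with each other and with $H$, since $\kappa$ depends only on $I$. Together with $H$, they are independent on an open and dense set. Being first integrals, they have the same expression in collar coordinates. Under the assumption of $(iv)$ they are preserved by the gluing at $\eps=0$, so they define analytic functions on $M_0$.
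\end{proof}

\subsection{Switches, channels and auxiliary maps}\label{s22}

We write $N=N_1\times N_2$, where $N_1=\T^2$ has the coordinates $(\theta_1,I_1)$ and $N_2=(\T^2)^{d-1}$ has the coordinates $(\theta_i,I_i)$, $2\leq i\leq d$. For $j=1,2$, we define the \emph{window}
\[ W_j=\{|\sin2\pi I_j|<|\eps|\}. \]
Depending on the context, it is a subset of $N$, of $N_j$, or of the circle of the variable $I_j$. We set $\Gamma_j=\{|\sin2\pi I_j|=|\eps|\}$, which is the boundary of $W_j$ when $\eps\neq0$.

\subsubsection{Switches}

\begin{lemma}\label{switch}
Let $j\in\{1,2\}$ and let $a\neq b$ be two sheets. There is a word $\sigma_j^{ab}$ with the following properties.
\begin{enumerate}
\item[$(i)$] For $E=0$, all points with $z\notin\Gamma_j$ are regular. The word does not change $z$; it exchanges the sheets $a$ and $b$ if $z\in W_j$, and it is the identity otherwise.
\item[$(ii)$] For $\eps=0$ and any $E$, all points with $\sin2\pi I_j\notin\{-4E,8E\}$ are regular. The word preserves each sheet, and only adds to $\theta_j$ a function of $I_j$, $E$ and the sheet.
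\end{enumerate}
All the admissible families in this word preserve $I$.
\end{lemma}

\begin{proof}
For $\kappa=\kappa_\pm=\frac14(\sin2\pi I_j\pm\eps)$, the flow of $\kappa$ only moves $\theta_j$, and it does not depend on $\eps$. Consider the word
\[ \sigma_\pm=\varphi_\kappa^{-\log2}[a]\;\varphi_\kappa^{-\log2}[b]\;S[-\kappa/2;a,b]\;S[-\kappa/2;a,b]\;S[\kappa;a,b]. \]
The exchanges made by the two equal factors cancel, so $\sigma_\pm$ exchanges $a$ and $b$ if and only if $\kappa_\pm+E<0$. For $E=0$, on these two sheets $z$ follows the flow of $\kappa$ for the total time
\[ \log|\kappa|-\tfrac12\log|\kappa/2|-\tfrac12\log|\kappa/2|-\log2=0. \]
We set $\sigma_j^{ab}=\sigma_+\sigma_-$. Outside $\Gamma_j$, exactly one of $\kappa_+$ and $\kappa_-$ is negative if and only if $z\in W_j$, which gives $(i)$. For $\eps=0$ we have $\kappa_+=\kappa_-$, so all the exchanges cancel, which gives $(ii)$.
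\end{proof}

With these switches, a map can be made to act on a window only. Let $G$ and $G'$ be admissible families acting only on the factor $N_{3-j}$, so that they preserve $I_j$. Let $\sigma=\sigma_j^{ab}$, and consider the word
\begin{equation}\label{comm}
\big(\sigma\,G[b]\,\sigma\big)\;G'[a]\;\big(\sigma\,G^{-1}[b]\,\sigma\big)\;G'^{-1}[a].
\end{equation}

\begin{lemma}\label{control}
For $E=0$, all points with $z\notin\Gamma_j$ are regular for the word~\eqref{comm}. It acts as the commutator $[G,G']=GG'G^{-1}G'^{-1}$ on $W_j\times\{a\}$, and as the identity elsewhere.
\end{lemma}

\begin{proof}
All the factors preserve $I_j$. Over $W_j$, the word $\sigma\,G^{\pm1}[b]\,\sigma$ acts as $G^{\pm1}[a]$. Outside the closure of $W_j$ it acts as $G^{\pm1}[b]$, which commutes with $G'[a]$.
\end{proof}

\subsubsection{Channels}

Let
\[ h(I)=I_1I_2+\tfrac12(I_3^2+\cdots+I_d^2),\qquad g(x)=\frac1{2+\cos2\pi x}. \]
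The Hessian of $h$ is an invertible integer matrix, so the twist map $L(\theta,I)=(\theta+\nabla h(I),I)$ is well defined on $N$. The Fourier coefficients $\hat g_l=3^{-1/2}(\sqrt3-2)^{|l|}$ are all non-zero. For $j=1,2$, we define the admissible family
\[ F_j(\theta,I)=L\big(\theta,I-\eps g'(\theta_j)e_j\big), \]
where $e_j$ is the $j$-th vector of the canonical basis. These are the kicked systems of \S\ref{channels}.

\begin{proposition}\label{chan}
Let $0<|\eps|<1/2$, $j\in\{1,2\}$ and $O_j=\bigcup_{k\in\Z}F_j^k(W_j)$.
\begin{enumerate}
\item[$(i)$] The set $O_j$ is open and dense in $N$.
\item[$(ii)$] Almost every point of $N\setminus O_j$ lies on an invariant analytic Lagrangian torus, disjoint from $W_j\cup\Gamma_1\cup\Gamma_2$, on which $F_j$ is analytically conjugate to a Diophantine translation.
\item[$(iii)$] For every $0<\eta<1$, we have $\Leb(O_j)\leq C_\eta|\eps|^\eta$.
\end{enumerate}
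\end{proposition}

\begin{proof}
By symmetry we take $j=1$. The map $F_1$ preserves $I_2,\dots,I_d$, translates $\theta_i$ by $I_i$ for $i\geq3$, and acts on the other variables by
\[ I_1'=I_1-\eps g'(\theta_1),\qquad \theta_1'=\theta_1+I_2,\qquad \theta_2'=\theta_2+I_1'. \]
If $I_2=p/q$ in lowest terms, then $F_1^q$ fixes $\theta_1$ and translates $I_1$ by
\[ -\eps\sum_{r=0}^{q-1}g'(\theta_1+r/q). \]
This analytic function of $\theta_1$ is not constant, because $\hat g_q\neq0$. So it is irrational for all but countably many $\theta_1$, and then the orbit enters $W_1$. This proves $(i)$.

Now let $I_2=\beta$ be Diophantine, and let $w_\beta$ and $v_\beta$ be the analytic functions on $\T$, with zero average, such that
\[ w_\beta(x+\beta)-w_\beta(x)=-g'(x),\qquad v_\beta(x+\beta)-v_\beta(x)=w_\beta(x+\beta). \]
Then $J=I_1-\eps w_\beta(\theta_1)\in\T$ is invariant. Fixing $(J,\beta,I_3,\dots,I_d)$ defines an invariant analytic Lagrangian torus. In the coordinates $(\theta_1,\theta_2-\eps v_\beta(\theta_1),\theta_3,\dots,\theta_d)$, the map on this torus is the translation by $(\beta,J,I_3,\dots,I_d)$. Replacing $I_1$ by $J$ preserves the Lebesgue measure. Hence almost every point of $N$ lies on such a torus for which the translation is Diophantine and which is disjoint from $\Gamma_2$.

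The torus meets $W_1$ if and only if $J$ belongs to $W_1-\eps w_\beta(\T)$. This set is the whole circle or a union of at most two open arcs, and its length is at most $|\eps|(1+4\sup|w_\beta|)$. If $J$ belongs to it, the torus is contained in $O_1$ by minimality. Otherwise the torus is disjoint from $O_1$, and it is also disjoint from $\Gamma_1$ unless $J$ is an endpoint of one of the arcs. This proves $(ii)$, and gives
\[ \Leb(O_1)\leq\int_\T\min\{1,|\eps|(1+4\sup|w_\beta|)\}\,d\beta\leq|\eps|^\eta\int_\T(1+4\sup|w_\beta|)^\eta\,d\beta. \]
The last integral is finite for $\eta<1$, since
\[ \int_\T(\sup|w_\beta|)^\eta\,d\beta\leq\sum_{l\neq0}|2\pi l\hat g_l|^\eta\int_\T\frac{d\beta}{|e^{2\pi il\beta}-1|^\eta} \]
and the integrals on the right are finite and independent of $l$.
\end{proof}

\subsubsection{Auxiliary maps}

We now choose the map $T_j$ which will move the variables of $N_j$. We write $N_j=(\T^2)^k$, with $k=1$ or $k=d-1$, the first factor being that of $(\theta_j,I_j)$. We consider two cases, one for each theorem.

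\medskip

$(C.1)$ The map $T_j$ is a product of $k$ skew products
\[ (\theta,I)\in\T^2\longmapsto(\theta+\alpha_i,I+\eps s_i(\theta)),\qquad 1\leq i\leq k, \]
where $\alpha_i\in\T$, and $s_i$ is an even analytic function on $\T$ with zero average.

\medskip

$(C.2)$ The map $T_j$ is the product of $k$ copies of the hyperbolic automorphism
\[ A=\begin{pmatrix}3&-1\\1&0\end{pmatrix}=\left[\begin{pmatrix}1&1\\0&1\end{pmatrix},\begin{pmatrix}1&0\\1&1\end{pmatrix}\right]. \]

In case $(C.2)$, $T_j$ is a commutator of two constant admissible families acting only on $N_j$. In case $(C.1)$, let $R$ be the product of the translations $\theta\mapsto\theta+\alpha_i/2$, let $Q$ be the product of the shears $I\mapsto I+\eps s_i(\theta)/2$, and let $\iota=-\mathrm{Id}$ on $N_j$. These families are admissible, because the $s_i$ have zero average. As the $s_i$ are even, $\iota$ conjugates both $R$ and $Q$ to their inverses. Therefore
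\begin{equation}\label{twocomm}
T_j=R^2Q^2=[R,\iota]\,[Q,\iota].
\end{equation}
Note that for $\eps=0$, the maps $R$, $Q$ and $\iota$ preserve all the functions $\cos2\pi I_i$.

\begin{proposition}\label{aux}
In case $(C.2)$, and in case $(C.1)$ for a suitable choice of the $\alpha_i$ and $s_i$ independent of $\eps$, the following holds for every $0<|\eps|<1/2$. The map $T_j$ is ergodic, and its first return map $\widehat T_j$ to $W_j\subset N_j$ is weakly mixing.
\end{proposition}

\begin{proof}
We drop the index $j$. For a complex number $\lambda$ of modulus one, consider the unitary operator on $L^2((\T^2)^k)$
\[ V_\lambda f=\lambda^{-\one_W}\,f\circ T. \]
It is enough to prove that $T$ is ergodic and that $V_\lambda$ has no non-zero fixed vector for $\lambda\neq1$. Indeed, $\widehat T$ is then ergodic, so an eigenfunction of $\widehat T$ has constant modulus. Extend it by giving each point the value it takes at the first entrance of that point in $W$. If $\lambda$ is the eigenvalue, the extension is a fixed vector of $V_\lambda$, so $\lambda=1$.

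Since $W$ involves only the first factor, $V_\lambda=V'_\lambda\otimes V''$, where $V'_\lambda$ is the analogous operator on $L^2(\T^2)$ and $V''$ is unitary. A non-zero fixed vector of $V_\lambda$ is the kernel of a non-zero Hilbert--Schmidt operator $B$ such that $BB^*$ commutes with $V'_\lambda$. An eigenspace of $BB^*$ with non-zero eigenvalue is finite-dimensional and invariant under $V'_\lambda$. Thus:
\begin{equation}\label{tensor}
\text{if $V'_\lambda$ has no eigenvector, then $V_\lambda$ has no non-zero fixed vector.}
\end{equation}
In case $(C.2)$, $T$ is ergodic, and the result follows from~\eqref{tensor} and Lemma~\ref{lemB}.

In case $(C.1)$ we use Baire's theorem. Let $\mathcal A$ be the Banach space of the real functions $s(x)=\sum_{l\geq1}c_l\cos2\pi lx$ with finite norm $\sum|c_l|e^l$. The parameter $\xi=(\alpha_i,s_i)_{1\leq i\leq k}$ ranges in the complete metric space $(\T\times\mathcal A)^k$. For a character $\chi$ of $(\T^2)^k$, let
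\[ p_\chi(\xi,\eps,\lambda)=\inf_{m\geq1}\Big\|\frac1m\sum_{r=0}^{m-1}V_\lambda^r\chi\Big\|_{L^2}. \]
By von Neumann's ergodic theorem, this is the norm of the projection of $\chi$ on the fixed vectors of $V_\lambda$. It is an infimum of continuous functions, so it is upper semi-continuous. By compactness, for every integer $\nu\geq2$ the following sets are open:
\begin{align*}
\mathcal G_{\chi,\nu}&=\{\xi\;|\;p_\chi(\xi,\eps,\lambda)<1/\nu\ \text{ whenever }1/\nu\leq|\eps|\leq1/2,\ |\lambda-1|\geq1/\nu\},\\
\mathcal G'_{\chi,\nu}&=\{\xi\;|\;p_\chi(\xi,\eps,1)<1/\nu\ \text{ whenever }1/\nu\leq|\eps|\leq1/2\},\qquad\chi\neq1.
\end{align*}
Any $\xi$ in the intersection of these countably many sets has the required properties. It remains to prove that each of them is dense.

For $\mathcal G_{\chi,\nu}$ we only change $(\alpha_1,s_1)$. Choose a rational $p/q$ close to $\alpha_1$, and replace $s_1$ by a nearby trigonometric polynomial whose harmonics of order $1$ and $q$ are non-zero. For irrational $\alpha_1$, we have $s_1(x)=w(x+\alpha_1)-w(x)$, where $w$ is a trigonometric polynomial whose first harmonic is non-zero. Its harmonic of order $q$ tends to infinity as $\alpha_1$ tends to $p/q$. So if we take for $\alpha_1$ a Liouville number close enough to $p/q$, then $\max w-\min w>\nu$. By Lemma~\ref{lemA} and~\eqref{tensor}, $p_\chi$ vanishes for all $\lambda\neq1$ and $1/\nu\leq|\eps|\leq1/2$.

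For $\mathcal G'_{\chi,\nu}$, number the coordinates from $1$ to $k$ and write $\chi=e^{2\pi i(l\cdot\theta+l'\cdot I)}$. If $l'=0$, it is enough to arrange that $l\cdot\alpha\notin\Z$. Otherwise, let $l'_{i_0}\neq0$. We make all the $\alpha_i$ rational, with a common denominator $q$, and we make the harmonic of order $q$ of $s_{i_0}$ non-zero. Then $T^q$ fixes $\theta$, and for all $m\geq1$,
\[ \chi\circ T^{qm}=e^{2\pi im\eps\psi(\theta)}\chi,\qquad \psi(\theta)=\sum_{i=1}^kl'_i\sum_{r=0}^{q-1}s_i(\theta_i+r\alpha_i). \]
The function $\psi$ is analytic and not constant, so $\eps\psi\notin\Z$ almost everywhere for each $\eps\neq0$. Hence the averages of $\chi\circ T^{qm}$ tend to zero. So $\chi$ is orthogonal to the $T^q$-invariant functions, and $p_\chi(\xi,\eps,1)=0$.
\end{proof}

\subsection{Proof of the theorems}\label{s23}

\subsubsection{The word}

We take $T_1$ and $T_2$ from Proposition~\ref{aux}, in case $(C.1)$ for Theorem~\ref{thm1} and in case $(C.2)$ for Theorem~\ref{thm2}. To each $a\in\{1,2,3\}$ we attach an index $j(a)$ by
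\[ j(1)=j(3)=1,\qquad j(2)=2, \]
and we define the open subsets of $X$
\[ \mathcal D=\bigcup_{a=1}^3W_{j(a)}\times\{a\},\qquad \mathcal C=(W_1\cap W_2)\times\{1\}\subset\mathcal D. \]
We consider four words, and describe their action for $E=0$. Let
\[ F=\prod_{a=1}^3F_{j(a)}[a]\;F_{j(a)}^{-1}[\bar a],\qquad \Lambda=\prod_{a=1}^3\sigma_{j(a)}^{a\bar a}. \]
So $F$ runs the map $F_{j(a)}$ forwards on the sheet $a$ and backwards on the sheet $\bar a$, and $\Lambda$ exchanges these two sheets over $W_{j(a)}$.

Each $T_j$ is a product of one or two commutators of admissible families acting only on $N_j$. By Lemma~\ref{control}, applied with $b=\bar a$, there is a product $K$ of words of the form~\eqref{comm} which acts as $T_{3-j(a)}$ on $W_{j(a)}\times\{a\}$, for $a=1,2,3$, and as the identity outside $\mathcal D$.

Finally, let
\[ \Pi=(\sigma_2^{23}\,\sigma_1^{12})^2. \]
Over $W_1\cap W_2$ it permutes the sheets according to the cycle $1\to2\to3\to1$. Elsewhere at most one of the two switches acts, and it acts twice, so $\Pi$ is the identity.

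The map $\Psi=\Pi K$ preserves $\mathcal D$ and is the identity outside $\mathcal D$. We define $M$ and $H_\eps$ by applying Proposition~\ref{real} to the word
\[ P=\Pi\,K\,\Lambda\,F. \]

\subsubsection{The unperturbed system}\label{unpert}

Let $\eps=0$, and assume that $\sin2\pi I_j\notin\{-4E,8E\}$ for $j=1,2$. By Lemma~\ref{switch}$(ii)$, a switch $\sigma_j^{ab}$ preserves the sheets, and it commutes with the maps of type $(E.1)$ which act only on $N_{3-j}$. So in a word~\eqref{comm}, the maps $G$ and $G'$ cancel with their inverses. Moreover $F_1=F_2=L$. Therefore these points are regular, and on each sheet $a$ the return map has the form
\[ P_{0,E}(\theta,I)=(\theta+\varpi_a(E,I),I). \]
The flow-outs of the tori $\T^d\times\{I\}$ are invariant Lagrangian tori of dimension $n$. By Proposition~\ref{real}$(iii)$, they form an analytic fibration of an open and dense subset of $M$, with coordinates $(E,I,a)$ on the base. The Arnold--Liouville theorem gives analytic action-angle coordinates near each of them.

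For $E=0$ the switches are the identity, so $\varpi_a(0,I)=\pm\nabla h(I)$. The corresponding tori fill an open set of full measure in $\Sigma_0$. In a suitable basis of the homology, their frequency is proportional to $(\pm\nabla h(I),1)$. Since $\nabla^2h$ is invertible, the direction of the frequency is a local diffeomorphism on the space of tori of $\Sigma_0$. This is equivalent to the non-vanishing of~\eqref{arnold}, so $H_0$ is non-degenerate on $\Sigma_0$.

In case $(C.1)$, the admissible families in $P$ are those of the switches, the $F_j^{\pm1}$, and those of~\eqref{twocomm} with their inverses. For $\eps=0$ they all preserve the functions $\cos2\pi I_i$. By Proposition~\ref{real}$(iv)$, $H_0$ is integrable with analytic integrals.

In case $(C.2)$, we choose disjoint small open balls $B_m$ in the base of the fibration, each relatively compact in the base, whose union is dense. Let $I^{(m)}$ be the $I$-coordinate of the centre of $B_m$. Let $\rho_m$ be a smooth function on the base which is positive and analytic in $B_m$ and vanishes outside. The map $(E,I)\mapsto(E,\rho_m\cdot(I-I^{(m)}))$ has non-zero Jacobian at the centre of $B_m$, hence on an open and dense subset of $B_m$. We lift the $\R^d$-valued functions $\rho_m\cdot(I-I^{(m)})$ to smooth compactly supported functions on $M$. If the constants $c_m>0$ decrease fast enough, the series
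\[ (f_1,\dots,f_d)=\sum_mc_m\,\rho_m\cdot(I-I^{(m)}) \]
converges in the $C^\infty$ topology. The functions $H_0,f_1,\dots,f_d$ are constant on the Lagrangian fibres, so they are in involution, and they are independent on an open and dense set. Thus $H_0$ is integrable with smooth integrals.

\subsubsection{The perturbed return map}

From now on $0<|\eps|<\eps_0$ and $E=0$, and we write $P$ for $P_{\eps,0}$. The set
\[ O=\bigcup_{a=1}^3O_{j(a)}\times\{a,\bar a\} \]
contains $\mathcal D$ and is preserved by $F$, $\Lambda$ and $\Psi$, hence by $P$. It is open and dense in $X$ by Proposition~\ref{chan}$(i)$.

\begin{proposition}\label{ergo}
Almost every orbit of $P$ in $O$ meets $\mathcal C$, and the first return map of $P$ to $\mathcal C$ is $\widehat T_1\times\widehat T_2^{\,2}$. In particular, $P$ is ergodic on $O$.
\end{proposition}

\begin{proof}
We disregard the null set of points whose orbit contains a non-regular point. We first show that the first return map of $P$ to $\mathcal D$ is $\Psi$. Let $(z,a)\in\mathcal D$ and $j=j(a)$. Let $r\geq1$ be the first return time of $z$ to $W_j$ under $F_j$, which is finite almost everywhere. For $0<m<r$ the point $F_j^mz$ is outside $W_j$, so $\Lambda$ and $\Psi$ do not act, and
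\[ P^m(z,a)=(F_j^mz,a)\notin\mathcal D. \]
At step $r$, the switch $\Lambda$ sends the point to the sheet $\bar a$, on which $\Psi$ is the identity. The point then retraces its path:
\[ P^{r+m}(z,a)=(F_j^{r-m}z,\bar a)\notin\mathcal D,\qquad 0\leq m<r. \]
At step $2r$, the map $F$ brings it to $(z,\bar a)$, and $\Lambda$ brings it back to $(z,a)$. Hence
\begin{equation}\label{mirror}
P^{2r}(z,a)=\Psi(z,a)\in\mathcal D.
\end{equation}

By Poincar\'e's recurrence theorem, almost every point of $O_j$ visits $W_j$ under $F_j$ at both positive and negative times. So almost every point of $O$ on a sheet $\bar a$ reaches $\mathcal D$, and almost every point of $O$ on a sheet $a$ reaches the sheet $\bar a$. Thus almost every orbit in $O$ meets $\mathcal D$.

It remains to follow $\Psi$ on $\mathcal D$. Write $z=(z_1,z_2)\in N_1\times N_2$. On the sheet $1$, the point $z_1\in W_1$ is fixed, and $T_2$ is applied to $z_2$ until it lands in $W_2$. At that step, $\Pi$ moves the point to the sheet $2$. There $z_2\in W_2$ is fixed, and $T_1$ is applied to $z_1$ until it lands in $W_1$. The point then moves to the sheet $3$, where $T_2$ is applied until $z_2$ lands in $W_2$ again, and it goes back to the sheet $1$. Since $T_1$ and $T_2$ are ergodic, each of these stages ends for almost every point. So almost every orbit of $\Psi$ in $\mathcal D$ meets $\mathcal C$, and the first return map to $\mathcal C$ is
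\[ (z_1,z_2)\longmapsto(\widehat T_1z_1,\widehat T_2^{\,2}z_2). \]
By Proposition~\ref{aux}, this is a product of two weakly mixing maps, so it is ergodic.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm1}}

The assertions on $H_0$ were proved in \S\ref{unpert}. The argument below applies in both cases $(C.1)$ and $(C.2)$.

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $U_\eps$ be the union of the orbits of the flow which meet $\mathcal C$. It is invariant, and it is open because $\mathcal C$ is an open subset of a transverse section. By Proposition~\ref{ergo} and Proposition~\ref{real}$(ii)$, it coincides modulo a null set with the part of the special flow lying over $O$. Hence the flow is ergodic on $U_\eps$.

Consider a non-empty open subset of $\Sigma_\eps$. Almost every orbit meets $X$, so the orbits through this subset meet $X$ along a non-empty open set. The latter intersects $O$ in a set of positive measure, and so it intersects $U_\eps$. Hence $U_\eps$ is dense. The restriction of $\mu_\eps$ to $U_\eps$ is then an ergodic measure whose support is $\Sigma_\eps$, and almost every orbit in $U_\eps$ is dense in $\Sigma_\eps$. This proves $(1)$. It also shows that $\Sigma_\eps$ is connected, and so is $\Sigma_0$, which is diffeomorphic to it.

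By Proposition~\ref{chan}$(ii)$, almost every point of $X\setminus O$ on a sheet $a$ or $\bar a$ lies on a Lagrangian torus $\mathcal T$ of this sheet, which is invariant under $F$ and avoids $W_{j(a)}\cup\Gamma_1\cup\Gamma_2$. By Lemma~\ref{switch}$(i)$ and Lemma~\ref{control}, every point of $\mathcal T$ is regular for $\Lambda$, $K$ and $\Pi$, and is fixed by them. So $P=F$ on $\mathcal T$, where it is analytically conjugate to a Diophantine translation, and $\tau_\eps$ is analytic on $\mathcal T$. The flow-out of $\mathcal T$ is an invariant analytic Lagrangian torus of $M$. An analytic roof over a Diophantine translation is analytically cohomologous to a constant, so this is a KAM torus. This proves $(2)$.

Finally, by H\"older's inequality, for every $1<p<\infty$,
\[ \mu_\eps(U_\eps)=\frac{\int_O\tau_\eps}{\int_X\tau_\eps}\leq\|\tau_\eps\|_{L^p}\,\Leb(O)^{1-1/p}. \]
So $(3)$ follows from Proposition~\ref{real}$(ii)$ with $p$ large, and from Proposition~\ref{chan}$(iii)$ with an exponent close to $1$.
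\end{proof}

\subsubsection{Proof of Theorem~\ref{thm2}}

\begin{proof}[Proof of Theorem~\ref{thm2}]
We are in case $(C.2)$, and only $(4)$ remains to be proved. For almost every point of $\mathcal C$, the orbit of $P$ stays regular, so its itinerary until the next return to $\mathcal C$ is locally constant. The cancellation~\eqref{mirror} then holds on a neighbourhood of the point. So near this point, the return map of the flow to $\mathcal C$ is the linear map $T_1^{r_1}\times T_2^{r_2}$, for some integers $r_1,r_2\geq1$.

Let $\varrho>1$ be the largest eigenvalue of $A$. The unstable and stable directions of the $d$ copies of $A$ span two constant subspaces of dimension $d$. The derivative of the $m$-th return preserves them, expands the first one by at least $\varrho^m$, and contracts the second one by at least the same factor. Since $X$ is a compact transverse section, this derivative is, up to uniformly bounded changes of norm, the derivative of the flow on $T\Sigma_\eps/\R X_{H_\eps}$ at the time $t_m$ of the $m$-th return. The return time to $\mathcal C$ is integrable, because $\mu_\eps$ is finite. By Birkhoff's theorem, $t_m/m$ has a finite limit almost everywhere. Hence there are $d=n-1$ positive and $d$ negative Lyapunov exponents at almost every point of $U_\eps$.
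\end{proof}

\appendix

\section{Technical lemmas}\label{app}

In this appendix $(\theta,I)\in\T^2$, $0<|\eps|\leq1/2$, and $W=\{|\sin2\pi I|<|\eps|\}$. For a measure-preserving map $T$ of $\T^2$ and complex numbers $c$ and $\lambda$ of modulus one, we consider the equation
\begin{equation}\label{coh}
f\circ T=c\,\lambda^{\one_W}f,\qquad f\in L^2(\T^2).
\end{equation}
Its non-zero solutions are the eigenvectors of the operator $V'_\lambda$ in the proof of Proposition~\ref{aux}. The first lemma uses the classical argument of isolated discontinuities for step cocycles over a rotation (see \cite{Vee69}). The second one is a form of Hopf's argument.

\begin{lemma}\label{lemA}
Let $\alpha$ be a Liouville number, and let $w$ be a real trigonometric polynomial whose first harmonic is non-zero and such that $|\eps|(\max w-\min w)>1$. Let
\[ T(\theta,I)=\big(\theta+\alpha,\;I+\eps w(\theta+\alpha)-\eps w(\theta)\big). \]
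If~\eqref{coh} has a non-zero solution, then $\lambda=1$.
\end{lemma}

\begin{proof}
In the coordinates $(\theta,J)$, where $J=I-\eps w(\theta)$, the equation reads, for almost every $J$,
\[ f_J(\theta+\alpha)=c\,\phi_J(\theta)f_J(\theta),\qquad \phi_J(\theta)=\lambda^{\one_W(J+\eps w(\theta))}. \]
The map $\theta\mapsto J+\eps w(\theta)$ from $\T$ to $\T$ is onto. For $J$ outside a finite set, the four boundary points of $W\subset\T$ are regular values of this map. We choose an open interval $\Delta$ avoiding this finite set, such that $f_J$ is a non-zero solution for all $J$ in a subset $\Delta'\subset\Delta$ of positive measure. For these $J$ the modulus of $f_J$ is constant, and we may assume that it is $1$.

For $J\in\Delta$, the preimages of the boundary of $W$ are distinct points $x_0(J),\dots,x_k(J)$, which depend analytically on $J$. The function $\phi_J$ is constant between these points, and it is multiplied by $\lambda^{\pm1}$ across each of them. Each function $J+\eps w(x_i(J))$ is constant, so $x_i$ is not constant.

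We claim that $x_i-x_0$ is not constant for $i\geq1$. Indeed, if $x_i-x_0=t\notin\Z$, then $w(x+t)-w(x)$ is constant on an interval, hence everywhere. This is impossible, because the first harmonic of $w$ is non-zero.

So the image of the Lebesgue measure of $\Delta$ under $x_i-x_0$ is absolutely continuous. By the Riemann--Lebesgue lemma, the distribution of $q(x_i-x_0)$ in $\T$ becomes uniform as the integer $q$ tends to infinity. Fix $0<\gamma<1/2$ such that $4k\gamma<\Leb(\Delta')$. Then, for all large $q$, the set of $J\in\Delta'$ such that
\begin{equation}\label{sep}
\mathrm{dist}\big(q(x_i(J)-x_0(J)),\Z\big)\geq\gamma,\qquad 1\leq i\leq k,
\end{equation}
has measure at least $\Leb(\Delta')/2$. As $\alpha$ is Liouville, there are irreducible fractions $p/q$, with $q\to\infty$, such that $q^2|\alpha-p/q|\to0$. Some $J\in\Delta'$ satisfies~\eqref{sep} for infinitely many of them. We fix this $J$ and keep only these fractions.

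Let $\phi^{(q)}(\theta)=\prod_{r=0}^{q-1}\phi_J(\theta+r\alpha)$. On the one hand, $\phi^{(q)}(\theta)=c^{-q}f_J(\theta+q\alpha)/f_J(\theta)$ and $q\alpha\to0$ in $\T$, so
\[ \|\phi^{(q)}-c^{-q}\|_{L^1}\to0. \]
On the other hand, the factors of $\phi^{(q)}$ jump at the points $x_i-r\alpha$, which are at distance $o(1/q)$ from the points $x_i-rp/q$. By~\eqref{sep}, for large $q$, each of the $q$ points $x_0-r\alpha$ is at distance at least $\gamma/(2q)$ from all the other ones. On the two intervals of length $\gamma/(4q)$ adjacent to such a point, $\phi^{(q)}$ is constant, and the ratio of its two values is $\lambda^{\pm1}$. These $2q$ intervals are disjoint, so
\[ \|\phi^{(q)}-c^{-q}\|_{L^1}\geq\frac\gamma4\,|\lambda-1|. \]
Hence $\lambda=1$.
\end{proof}

\begin{lemma}\label{lemB}
Let $T=A$ be the automorphism of $(C.2)$. If~\eqref{coh} has a non-zero solution, then $\lambda=1$.
\end{lemma}

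\begin{proof}
By ergodicity we may assume that $|f|=1$. Let $u$ and $v$ be the eigenvectors of $A$ with eigenvalues $\varrho>1$ and $\varrho^{-1}$, normalized so that their $I$-components are equal to $1$. For a small $t>0$ and $m\in\Z$, we set $f_m=f\circ A^m$, $\psi_m=\one_W\circ A^m$, and
\begin{align*}
Z_m(z)&=\frac{f_m(z+tu+tv)\,f_m(z)}{f_m(z+tu)\,f_m(z+tv)},\\
D_m(z)&=\psi_m(z+tu+tv)-\psi_m(z+tu)-\psi_m(z+tv)+\psi_m(z).
\end{align*}
Equation~\eqref{coh} gives $Z_{m+1}=\lambda^{D_m}Z_m$.

For $m\geq0$, we group the four points into two pairs which differ by $tv$, so that their images under $A^m$ differ by $t\varrho^{-m}v$. For $m<0$, we group them into two pairs which differ by $tu$. Since $A$ preserves the measure and translations act continuously on $L^1$, it follows that $Z_m\to1$ in measure as $m\to\pm\infty$. The same grouping gives
\[ \Leb\{D_m\neq0\}\leq Ct\varrho^{-|m|}, \]
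with $C$ independent of $t$ and $m$. By the Borel--Cantelli lemma, the sum $D=\sum_{m\in\Z}D_m$ has finitely many non-zero terms almost everywhere, and
\[ \lambda^D=1\quad\text{almost everywhere.} \]

It remains to show that $D=1$ on a set of positive measure. Let $I_*$ be the left endpoint of a component of $W\subset\T$. For small $t$, we have $D_0=1$ on the strip $B_t=\{I_*-2t<I<I_*-t\}$, which has measure $t$. Choose $m_0$, independent of $t$, such that $C\sum_{|m|>m_0}\varrho^{-|m|}<1/2$. For $0<|m|\leq m_0$, the set $\{D_m\neq0\}$ lies within distance $O(t)$ of $A^{-m}(\partial W)$. This is a finite union of closed straight lines, which are not horizontal because $A^m$ has no rational eigendirection. So $\{D_m\neq0\}$ meets $B_t$ in a set of measure $O(t^2)$. Therefore $D=1$ on a set of measure at least $t/2-O(t^2)$, which is positive for small $t$.
\end{proof}

\addcontentsline{toc}{section}{References}
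\begin{thebibliography}{CHPZ22}

\bibitem[AK70]{AK70} D.~V. Anosov and A.~B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. \textbf{23} (1970), 1--35.

\bibitem[Anz51]{Anz51} H.~Anzai, \emph{Ergodic skew product transformations on the torus}, Osaka Math. J. \textbf{3} (1951), 83--99.

\bibitem[Arn63]{Arn63} V.~I. Arnold, \emph{Proof of a theorem of A.~N. Kolmogorov on the invariance of quasi-periodic motions under small perturbations of the Hamiltonian}, Russian Math. Surveys \textbf{18} (1963), no.~5, 9--36.

\bibitem[Arn64]{Arn64} V.~I. Arnold, \emph{Instability of dynamical systems with several degrees of freedom}, Soviet Math. Dokl. \textbf{5} (1964), 581--585.

\bibitem[Bar89]{Bar89} D.~A. Barrington, \emph{Bounded-width polynomial-size branching programs recognize exactly those languages in $NC^1$}, J. Comput. System Sci. \textbf{38} (1989), 150--164.

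\bibitem[Ben73]{Ben73} C.~H. Bennett, \emph{Logical reversibility of computation}, IBM J. Res. Develop. \textbf{17} (1973), 525--532.

\bibitem[Ber21]{Ber21} P.~Berger, \emph{Coexistence of chaotic and elliptic behaviors among analytic, symplectic diffeomorphisms of any surface}, arXiv:2105.08354.

\bibitem[BT00]{BT00} A.~V. Bolsinov and I.~A. Taimanov, \emph{Integrable geodesic flows with positive topological entropy}, Invent. Math. \textbf{140} (2000), 639--650.

\bibitem[BK14]{BK14} A.~Bounemoura and V.~Kaloshin, \emph{Generic fast diffusion for a class of non-convex Hamiltonians with two degrees of freedom}, Mosc. Math. J. \textbf{14} (2014), 181--203.

\bibitem[BE80]{BE80} R.~Burton and R.~W. Easton, \emph{Ergodicity of linked twist maps}, Global theory of dynamical systems, Lecture Notes in Math. \textbf{819}, Springer, 1980, 35--49.

\bibitem[Car57]{Car57} H.~Cartan, \emph{Vari\'et\'es analytiques r\'eelles et vari\'et\'es analytiques complexes}, Bull. Soc. Math. France \textbf{85} (1957), 77--99.

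\bibitem[CHPZ22]{CHPZ22} J.~Chen, H.~Hu, Ya.~Pesin and K.~Zhang, \emph{The essential coexistence phenomenon in Hamiltonian dynamics}, Ergodic Theory Dynam. Systems \textbf{42} (2022), 592--613.

\bibitem[FF19]{FF19} G.~Farr\'e and B.~Fayad, \emph{Instabilities for analytic quasi-periodic invariant tori}, arXiv:1912.01575.

\bibitem[FS21]{FS21} B.~Fayad and M.~Saprykina, \emph{Topological weak mixing and diffusion at all times for a class of Hamiltonian systems}, arXiv:2104.05640.

\bibitem[FT82]{FT82} E.~Fredkin and T.~Toffoli, \emph{Conservative logic}, Internat. J. Theoret. Phys. \textbf{21} (1982), 219--253.

\bibitem[Gin95]{Gin95} V.~L. Ginzburg, \emph{An embedding $S^{2n-1}\to\R^{2n}$, $2n-1\geq7$, whose Hamiltonian flow has no periodic trajectories}, Internat. Math. Res. Notices (1995), no.~2, 83--97.

\bibitem[Gra58]{Gra58} H.~Grauert, \emph{On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math. \textbf{68} (1958), 460--472.

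\bibitem[GK14]{GK14} M.~Guardia and V.~Kaloshin, \emph{Orbits of nearly integrable systems accumulating to KAM tori}, arXiv:1412.7088.

\bibitem[Gul26]{Gul26} A.~Gulkanov, \emph{The Arnold diffusion conjecture for generic analytic Hamiltonian systems with three or more degrees of freedom}, arXiv:2612.36634.

\bibitem[Her92]{Her92} M.~R. Herman, \emph{Dynamics connected with indefinite normal torsion}, Twist mappings and their applications, IMA Vol. Math. Appl. \textbf{44}, Springer, 1992, 153--182.

\bibitem[Her98]{Her98} M.~R. Herman, \emph{Some open problems in dynamical systems}, Proceedings of the International Congress of Mathematicians (Berlin, 1998), Doc. Math., Extra Vol.~II, 797--808.

\bibitem[HPT13]{HPT13} H.~Hu, Ya.~Pesin and A.~Talitskaya, \emph{A volume preserving diffeomorphism with essential coexistence of zero and nonzero Lyapunov exponents}, Comm. Math. Phys. \textbf{319} (2013), 331--378.

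\bibitem[KS12]{KS12} V.~Kaloshin and M.~Saprykina, \emph{An example of a nearly integrable Hamiltonian system with a trajectory dense in a set of maximal Hausdorff dimension}, Comm. Math. Phys. \textbf{315} (2012), 643--697.

\bibitem[KZ20]{KZ20} V.~Kaloshin and K.~Zhang, \emph{Arnold diffusion for smooth systems of two and a half degrees of freedom}, Ann. of Math. Stud. \textbf{208}, Princeton University Press, 2020.

\bibitem[KZZ10]{KZZ10} V.~Kaloshin, K.~Zhang and Y.~Zheng, \emph{Almost dense orbit on energy surface}, XVIth International Congress on Mathematical Physics, World Scientific, 2010, 314--322.

\bibitem[Kat73]{Kat73} A.~B. Katok, \emph{Ergodic perturbations of degenerate integrable Hamiltonian systems}, Math. USSR-Izv. \textbf{7} (1973), 535--571.

\bibitem[NP12]{NP12} M.~Nassiri and E.~R. Pujals, \emph{Robust transitivity in Hamiltonian dynamics}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{45} (2012), 191--239.

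\bibitem[Nek77]{Nek77} N.~N. Nekhoroshev, \emph{An exponential estimate of the time of stability of nearly integrable Hamiltonian systems}, Russian Math. Surveys \textbf{32} (1977), no.~6, 1--65.

\bibitem[Par26]{Par26} J.~Paradela, \emph{Robustly transitive behavior in symplectic dynamics}, arXiv:2605.15922.

\bibitem[Vee69]{Vee69} W.~A. Veech, \emph{Strict ergodicity in zero dimensional dynamical systems and the Kronecker--Weyl theorem mod $2$}, Trans. Amer. Math. Soc. \textbf{140} (1969), 1--33.

\bibitem[Wil66]{Wil66} F.~W. Wilson, \emph{On the minimal sets of non-singular vector fields}, Ann. of Math. \textbf{84} (1966), 529--536.

\bibitem[Yoc92]{Yoc92} J.-C. Yoccoz, \emph{Travaux de Herman sur les tores invariants}, S\'eminaire Bourbaki, Ast\'erisque \textbf{206} (1992), 311--344.

\end{thebibliography}

\end{document}
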